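\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Two dimensional simple Riemannian manifolds of class $C^2$ are boundary distance rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a simple metric of class $C^2$ on the disc is determined by the distances between boundary points, up to a diffeomorphism fixing the boundary. The competing metric need only be of class $C^{1,1}$. No derivative of the curvature is used.
\end{abstract}

\section{Introduction and statement of the results}

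Let $g$ be a Riemannian metric on a compact manifold $M$ with boundary, and let $d_g$ be its distance function. The boundary rigidity problem asks to recover $g$ from the values of $d_g$ on $\partial M\times\partial M$. A diffeomorphism that fixes the boundary does not change these data, and neither does a change of the metric in a region avoided by all shortest paths. Michel \cite{M} conjectured that a simple metric is determined up to such a diffeomorphism.

For surfaces this was proved in nonpositive or negative curvature by Croke \cite{C1} and Otal \cite{O}, and in general by Pestov and Uhlmann \cite{PU}. Convexity of the boundary was removed in \cite{GMT}. In higher dimensions the conjecture is known within a conformal class \cite{Mu,C}, near the Euclidean metric \cite{BI}, and in the presence of a convex foliation \cite{SUV}. See \cite{Y} for a recent account.

The proof in \cite{PU} treats the normal operator of the geodesic X-ray transform as a pseudodifferential operator, and so it uses several derivatives of the curvature. The problem itself makes sense once geodesics are determined by their initial data, that is, for metrics of class $C^{1,1}$. Work at low regularity has concentrated on the linear problem. Ilmavirta and Kykk\"anen \cite{IK} proved injectivity of the X-ray transform on Lipschitz functions for simple $C^{1,1}$ metrics. Rougher integrands were treated in \cite{IKL,KMS} by analysing the transform for metrics of finite smoothness. In this paper we solve the nonlinear problem on surfaces for $C^2$ metrics, the class in which conjugate points are classically defined.

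From now on $M$ is the closed oriented disc. We write $SM$ for the unit circle bundle, $d\mu$ for the Liouville measure, $X$ for the geodesic vector field and $K$ for the Gauss curvature. If $g\in C^{1,1}$, then $X$ is Lipschitz and $K\in L^\infty$. As in \cite{IK}, we express the absence of conjugate points through the index form.

\begin{definition}\label{simple}
A metric of class $C^{1,1}$ on $M$ is {\bf simple} if
\begin{itemize}
\item[(i)] the geodesic curvature of $\partial M$ is positive;
\item[(ii)] every geodesic is a shortest path between its endpoints;
\item[(iii)] there is $c>0$ such that, for all $\varphi\in C_0^\infty(\operatorname{int}SM)$,
\[
Q(\varphi):=\int_{SM}\big(|X\varphi|^2-K|\varphi|^2\big)\,d\mu\ \ge\ c\int_{SM}|\varphi|^2\,d\mu .
\]
\end{itemize}
\end{definition}

Condition (ii) implies that no geodesic is trapped. For $C^2$ metrics, (iii) says that there are no conjugate points (see section 5). For smooth metrics the definition is therefore the usual one.

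\begin{theorem}\label{main}
Let $g_1\in C^2$ and $g_2\in C^{1,1}$ be simple metrics on $M$ such that
\[
d_{g_1}=d_{g_2}\quad\text{on }\partial M\times\partial M .
\]
Then $g_2=\psi^*g_1$ for a $C^2$ diffeomorphism $\psi:M\to M$ with $\psi|_{\partial M}=Id$.
\end{theorem}

This falls short of the main open question of the subject, Michel's conjecture in dimensions three and higher, on which we make no progress. We also leave open the case in which both metrics are only $C^{1,1}$.

Since the competitor lies in a class closed under weak limits, the theorem gives stability without any bound on derivatives of the curvature.

\begin{corollary}\label{stab}
Let $g\in C^2$ be simple. Let $g_j$ be simple metrics such that $g_j$ and $g_j^{-1}$ are bounded in $C^{1,1}$, and such that (i) and (iii) hold with uniform lower bounds. If $d_{g_j}\to d_g$ on $\partial M\times\partial M$, then $\psi_j^*g_j\to g$ in $C^1$ for some $C^2$ diffeomorphisms $\psi_j$ fixing the boundary.
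\end{corollary}

As in \cite{PU}, the essential step is to find the conformal class.

\begin{theorem}\label{conf}
Under the hypotheses of Theorem \ref{main}, there is a homeomorphism $\psi\in C^2(M,M)$ with $\psi|_{\partial M}=Id$ that maps $(\operatorname{int}M,g_2)$ conformally onto $(\operatorname{int}M,g_1)$.
\end{theorem}

We now state the results from which Theorem \ref{conf} follows. Embed $M$ in the torus $T^2$ and extend the metric without loss of regularity. An oriented orthonormal frame $e_1,e_2$ identifies the unit circle bundle with $\T=T^2\times S^1$, through $e(\theta)=\cos\theta\,e_1+\sin\theta\,e_2$. Let $V=\partial_\theta$. Every function has a Fourier expansion $u=\sum u_k$ with $Vu_k=iku_k$, and $u_0$ is the fibre average. We have $X=\eta_++\eta_-$, where $\eta_\pm$ changes $k$ by $\pm1$. For a function $f$ on $M$,
\[
\eta_-f=\tfrac12e^{-i\theta}(e_1+ie_2)f ,
\]
so $\eta_-f=0$ means that $f$ is holomorphic. A solution of $Xw=0$ is called a {\bf first integral}.

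The first two results are the analytic core of the paper.

\begin{theorem}\label{inj}
Let $g\in C^2$ be simple. If $u\in H^{-1}(\T)$ is supported in $SM$ and $VXu=0$, then $u=0$.
\end{theorem}

In particular, the geodesic X-ray transform of a simple $C^2$ metric is injective on $L^2(M)$. Indeed, suppose that $f$ integrates to zero over almost every geodesic. Its primitive along the flow, extended by zero, is then an $L^2$ solution of $Xu=f1_M$ on $\T$.

\begin{theorem}\label{surj}
Let $g\in C^2$ be simple. For every $F\in H^1(SM)$ there is $u\in H^1(SM)$ with $Xu=F$ and $u_0=0$.
\end{theorem}

This replaces the surjectivity of the adjoint X-ray transform in \cite{PU}. Instead of a parametrix we use a positive commutator estimate for $VX$, in the manner of H\"ormander's proof of the propagation of singularities \cite{H}. The difference between $X$ and a smooth approximation is controlled by the Coifman--Meyer commutator theorem. The part of $Xu$ annihilated by $V$ is controlled by velocity averaging, an idea from \cite{GLPS}.

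The next lemma carries first integrals from one metric to the other. We describe a unit vector at the boundary by its base point and by its angle $\beta$ with the oriented tangent. This identifies the boundaries of the two circle bundles $SM_{g_1}$ and $SM_{g_2}$.

\begin{lemma}\label{transfer}
Under the hypotheses of Theorem \ref{main}, the two metrics have the same arclength on $\partial M$, the same scattering relation and the same lengths of corresponding geodesics. For every first integral $w\in H^1(SM_{g_1})$ there is a first integral $w'\in H^1(SM_{g_2})$ with the same trace on the boundary. If $w$ is even, so is $w'$.
\end{lemma}

The last ingredient is a consequence of the Pestov identity. For Lipschitz functions it is essentially contained in \cite{IK}.

\begin{theorem}\label{energy}
Let $g\in C^{1,1}$ be simple and let $u\in H^1(\T)$ be supported in $SM$. If $Xu=f_{-1}+f_0+f_1$, then $Vu=0$ and $f_0=0$.
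\end{theorem}

We can now prove Theorem \ref{conf}. The argument is that of \cite{PU}, written with Fourier projections in place of the Hilbert transform, as in \cite{PSU}.

\begin{proof}[Proof of Theorem \ref{conf}]
Let $z$ be an isothermal coordinate for $g_1$ on a disc slightly larger than $M$. It is of class $C^{2,\alpha}$ for every $\alpha<1$. Apply Theorem \ref{surj} with $F=-Xz$. Then $z+u$ is a first integral in $H^1$ with fibre average $z$, and so is its even part $\tilde w$. Put
\[
w=\sum_{k\ge0}\tilde w_k\in H^1(SM_{g_1}).
\]
The function $Xw=-X(\tilde w-w)$ has no modes other than $k=-1$. Hence $Xw=\eta_-z=0$.

Let $w'$ be the even first integral of $g_2$ given by Lemma \ref{transfer}. At a boundary point, $\theta-\beta$ is constant along the fibre for either metric. Thus the trace of $w'$ has no negative modes, and its fibre average is $z|_{\partial M}$. It follows that
\[
v=\sum_{k\le-2}w'_k
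\]
has zero trace, so its extension by zero belongs to $H^1(\T)$. Comparing modes in $Xv=-X(w'-v)$ gives $Xv=-\eta_-w'_0$ on $SM$. Theorem \ref{energy} for $g_2$ yields $Vv=0$, and hence $v=0$. Therefore $z':=w'_0\in H^1(M)$ is holomorphic for $g_2$ and equals $z$ on $\partial M$.

Since $z'$ is harmonic for $g_2$ with $C^{2,\alpha}$ boundary values, Schauder theory gives $z'\in C^{2,\alpha}(M)$. It maps $\partial M$ homeomorphically onto the Jordan curve $z(\partial M)$. By the argument principle it maps $\operatorname{int}M$ conformally onto $z(\operatorname{int}M)$. Take $\psi=z^{-1}\circ z'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use Croke's argument \cite{C} for conformal metrics. Write $\psi^*g_1=\lambda^2g_2$ with $\lambda\ge0$. By Lemma \ref{transfer} and Santal\'o's formula, the two metrics have the same area $A$. If $\gamma$ is a geodesic of $g_2$ between boundary points $a$ and $b$, then
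\[
\int_\gamma\lambda\ \ge\ d_{g_1}(a,b)=d_{g_2}(a,b)=\operatorname{length}_{g_2}\gamma .
\]
Santal\'o's formula for $g_2$ now gives $\int\lambda\,dA_{g_2}\ge A$. Also $\int\lambda^2dA_{g_2}=A$. Hence $\int(\lambda-1)^2dA_{g_2}\le0$, and $\lambda=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
Every subsequence has a further subsequence converging in $C^1$ to a metric $g'\in C^{1,1}$. Along it the geodesics, the distances and the curvature of the boundary converge, and the Gauss curvatures converge weakly. So $g'$ is simple and has the boundary distances of $g$. By Theorem \ref{main}, $\psi^*g'=g$ for some $C^2$ diffeomorphism $\psi$ fixing the boundary. Then $\psi^*g_j\to g$ in $C^1$ along this subsequence, which proves the claim.
\end{proof}

Section 2 collects notation and commutator estimates. Theorems \ref{inj} and \ref{surj} are proved in section 3, Lemma \ref{transfer} in section 4, and Theorem \ref{energy} in section 5. Section 5 does not depend on sections 3 and 4.

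\section{Preliminaries and notation}

We take $e_1,e_2$ to be the Gram--Schmidt frame of the coordinates on $T^2$. Then
\[
X=e(\theta)+a(x,\theta)V ,
\]
where $-a$ is the connection form evaluated on $e(\theta)$. The coefficients are smooth in $\theta$. They are Lipschitz in $x$ if $g\in C^{1,1}$, and $C^1$ if $g\in C^2$. With $Y=[V,X]$, the structure equations are
\begin{equation}\label{struct}
[V,X]=Y,\qquad [V,Y]=-X,\qquad [X,Y]=KV .
\end{equation}
For nonsmooth $g$ they follow by approximation. The fields $X$, $Y$ and $V$ preserve $d\mu=\varrho^2dx\,d\theta$, where $\varrho=(\det g)^{1/4}$.

In sections 2 and 3, $(\cdot,\cdot)$ and $\|\cdot\|$ refer to the measure $dx\,d\theta$, and $\|\cdot\|_s$ is the norm of $H^s(\T)$. Covectors are written $\zeta=(\xi,v)$, with $\xi$ dual to $x$ and $v$ dual to $\theta$. We use the standard calculus of pseudodifferential operators on $\T$, with the left quantization $\Op$ and the classes $S^m=S^m_{1,0}$. Put $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$ and $\Lambda=\Op(\langle\zeta\rangle)$.

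For $0<h\le1$ let
\[
m_h(r)=\frac{r}{1+h^2r^2},\qquad \mu_h=m_h(\langle\zeta\rangle),\qquad A_h=\Op(\mu_h).
\]
For fixed $h$, $\|A_hu\|$ is equivalent to $\|u\|_{-1}$. As $h\to0$ it increases to $\|u\|_1$. The operators $A_h$ commute with $V$ and form a bounded set in $\Op S^1$. The operators $A_h\Lambda^{-1}$ and $h^2A_h\Lambda$ form a bounded set in $\Op S^0$. Since $A_h^{-1}=\Lambda^{-1}+h^2\Lambda$, every differential operator $Z$ satisfies
\begin{equation}\label{conj}
A_hZA_h^{-1}-Z=-(A_h\Lambda^{-1})\big([Z,\Lambda]\Lambda^{-1}\big)+(h^2A_h\Lambda)\big(\Lambda^{-1}[Z,\Lambda]\big).
\end{equation}

We use the following theorem of Coifman and Meyer \cite{CM} (see also \cite{T}). If $T\in\Op S^1$ and $b$ is Lipschitz, then
\begin{equation}\label{cm}
\|[T,b]\|_{L^2\to L^2}\le C\|b\|_{Lip},
\end{equation}
with $C$ uniform on bounded sets of symbols.

\begin{lemma}\label{comm}
Let $Z=\sum b^j\partial_j+c$ be skew-adjoint, with coefficients of Lipschitz norm at most $\epsilon$. Let $T$ range over a bounded set in $\Op S^0$. Then the operators
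\[
\Lambda^{-1}Z,\qquad A_hZA_h^{-1}-Z,\qquad [Z,T]
\]
have norm at most $C\epsilon$ on $L^2$, with $C$ independent of $h$.
\end{lemma}

\begin{proof}
The first operator is the adjoint of $-Z\Lambda^{-1}$. By \eqref{cm}, the operator
\[
[Z,\Lambda]\Lambda^{-1}=\sum[b^j,\Lambda]\partial_j\Lambda^{-1}+[c,\Lambda]\Lambda^{-1}
\]
has norm at most $C\epsilon$. Its adjoint is $\Lambda^{-1}[Z,\Lambda]$, so \eqref{conj} gives the second bound. The third follows from \eqref{cm} and
\[
[T,b\partial_j]=[T\partial_j,b]-T(\partial_jb)-b[\partial_j,T].\qedhere
\]
\end{proof}

Let $J_r$ denote convolution on $\T$ with an even mollifier of width $r$. Friedrichs' lemma states that, for a first order operator $Z$ with Lipschitz coefficients, $[Z,J_r]$ is uniformly bounded on $L^2$ and tends to zero strongly. If the coefficients are $C^1$, the same holds on $C^0$.

If $Z$ is skew-adjoint, the same holds on $H^{-1}$ as well. Indeed,
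\[
\partial_j[Z,J_r]=[Z,J_r]\partial_j+[[\partial_j,Z],J_r]
\]
shows that $[Z,J_r]$ is uniformly bounded on $H^1$. It is symmetric, so it is uniformly bounded on $H^{-1}$. Strong convergence follows by density.

\section{The geodesic X-ray transform}

In this section $g$ is simple and of class $C^2$. We work with
\[
P=\varrho X\varrho^{-1},
\]
which is skew-adjoint for $dx\,d\theta$ and has $C^1$ coefficients. Multiplication by $\varrho$ commutes with $V$ and is an isomorphism of $H^s$ for $|s|\le2$.

Approximate $g$ in $C^2$ by smooth metrics $g_\epsilon$, with corresponding operators $X_\epsilon$, $Y_\epsilon$, $P_\epsilon$. We choose the index so that the coefficients of the skew-adjoint operator
\[
Z=P-P_\epsilon
\]
have $C^1$ norm at most $\epsilon$.

Write $p=\zeta(X)$, $y=\zeta(Y)$ and $p_\epsilon=\zeta(X_\epsilon)$, and note that $v=\zeta(V)$. Let $X^\sharp$ be the lift of $X$ to $T^*\T$. It acts on fibrewise linear functions by $X^\sharp\zeta(B)=\zeta([X,B])$. By \eqref{struct},
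\begin{equation}\label{jac}
X^\sharp p=0,\qquad X^\sharp v=-y,\qquad X^\sharp y=Kv .
\end{equation}
The principal symbol of $[P_\epsilon,\Op(b)]$ is $X_\epsilon^\sharp b$.

The geodesic flow is $C^1$, so strict convexity, non-trapping and the absence of conjugate points persist when $M$ is slightly enlarged. Fix discs $M\subset M_1\subset M_2$, each contained in the interior of the next, such that $M_2$ has these three properties.

\begin{lemma}\label{escape}
There are quadratic forms $q$ and $\nu$ in $\zeta$, with coefficients in $C^\infty(\T)$, and constants $c_0,C_0>0$ with the following properties. The form $\nu$ is positive definite, $q$ is divisible by $v$, and for all small $\epsilon$
\begin{equation}\label{esc}
X_\epsilon^\sharp q-\frac{2|q|\,|X_\epsilon^\sharp\nu|}{\nu}+C_0p_\epsilon^2\ \ge\ c_0|\zeta|^2\qquad\text{over }SM_1 .
\end{equation}
\end{lemma}

\begin{proof}
On the interior of $SM_2$, let $t$ be the time elapsed since the geodesic entered $M_2$. Let $j$ be the solution of $X^2j+Kj=0$ with $j=0$ and $Xj=1$ at the point of entry. Then $j>0$. Let $-\sigma$ be the integral of $j^{-2}$ from the given point to the point of exit, so that $X\sigma=j^{-2}$. The functions $t$, $j$, $Xj$ and $\sigma$ are continuous and have continuous derivatives along $X$. Put
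\[
\lambda_1=v/j,\qquad \lambda_2=-jy-(Xj)v,\qquad \lambda_3=\lambda_1-\sigma\lambda_2 .
\]
By \eqref{jac}, $X^\sharp\lambda_1=\lambda_2/j^2$ and $X^\sharp\lambda_2=X^\sharp\lambda_3=0$. Define
\[
q^*=\lambda_1\lambda_2+\kappa t\lambda_1^2,\qquad \nu^*=p^2+\lambda_2^2+\lambda_3^2 .
\]
Then $\nu^*$ is positive definite, $X^\sharp\nu^*=0$, and
\[
X^\sharp q^*=\frac{\lambda_2^2+2\kappa t\lambda_1\lambda_2}{j^2}+\kappa\lambda_1^2 .
\]
Choose $\kappa>0$ with $\kappa t^2<j^2$ on $SM_1$. Then $X^\sharp q^*\ge c(y^2+v^2)$ there, for some $c>0$.

The forms $q^*$ and $\nu^*$ are polynomials in $p,y,v$. Replace their coefficients by mollifications, and replace $p$ and $y$ by $\zeta(X_{\epsilon'})$ and $\zeta(Y_{\epsilon'})$. This gives smooth forms $q$ and $\nu$ near $SM_1$, with $q$ still divisible by $v$. We have $X_{\epsilon'}\to X$ and $Y_{\epsilon'}\to Y$ in $C^1$. Together with Friedrichs' lemma on $C^0$, this shows that the coefficients of $q$, $\nu$, $X^\sharp q$ and $X^\sharp\nu$ converge uniformly on $SM_1$ to those of the starred forms.

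Since $p^2+y^2+v^2$ is comparable to $|\zeta|^2$, a sufficiently good approximation satisfies \eqref{esc} with $X$, $p$ and $2c_0$ in place of $X_\epsilon$, $p_\epsilon$ and $c_0$. Fix it, and extend $q$ and $\nu$ to $\T$ by a partition of unity. As $X_\epsilon\to X$ in $C^1$, \eqref{esc} holds for small $\epsilon$.
\end{proof}

It is important that $q$ and $\nu$ do not depend on $\epsilon$.

\begin{proposition}\label{est}
There is $C>0$ such that, for all $0<h\le1$ and all $u\in H^{-1}(\T)$ supported in $SM$ with $VPu\in H^{-2}$,
\begin{equation}\label{mainest}
\|A_hu\|\le C\big(\|\Lambda^{-1}A_hVPu\|+\|u\|_{-2}\big).
\end{equation}
\end{proposition}

\begin{proof}
By Friedrichs' lemma on $H^{-1}$, we have $J_ru\to u$ in $H^{-1}$ and
\[
VPJ_ru=J_rVPu+V[P,J_r]u\to VPu\quad\text{in }H^{-2}.
\]
So we may assume that $u$ is smooth and supported over a fixed compact subset $M'$ of $\operatorname{int}M_1$. Choose $\chi\in C_0^\infty(\operatorname{int}M_1)$ equal to $1$ near $M'$. Put
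\[
f=A_hu,\qquad P_h=A_hPA_h^{-1},\qquad G=\Lambda^{-1}P_hf .
\]
Then $VG=\Lambda^{-1}A_hVPu$. By pseudolocality, $\|(1-\chi)f\|\le C\|u\|_{-2}$.

Below, all constants are independent of $h$. They are also independent of $\epsilon$ and of a second parameter $\delta$, unless these appear as subscripts.

By Lemma \ref{comm},
\begin{equation}\label{split}
P_h=P_\epsilon+R_h+Z+Z_h,\qquad \|Z_h\|_{L^2\to L^2}\le C\epsilon ,
\end{equation}
where $R_h=A_hP_\epsilon A_h^{-1}-P_\epsilon$. For fixed $\epsilon$, \eqref{conj} shows that the $R_h$ form a bounded set in $\Op S^0$, with principal symbols $-X_\epsilon^\sharp\log\mu_h$. In particular,
\begin{equation}\label{G}
\|G-\Lambda^{-1}P_\epsilon f\|\le C\epsilon\|f\|+C_\epsilon\|f\|_{-1}.
\end{equation}

\smallskip
{\it Step 1: the positive commutator.}
Let $n=(1+\nu)^{1/2}$ and
\[
b_h=\frac{q}{n^2}\,\frac{m_h(n)^2}{\mu_h^2},\qquad B_h=\tfrac12\big(\Op(b_h)+\Op(b_h)^*\big).
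\]
Since $n$ is comparable to $\langle\zeta\rangle$, the ratio $m_h(n)/\mu_h$ is bounded above and below. The $b_h$ form a bounded set in $S^0$ that does not depend on $\epsilon$.

The operators $P_\epsilon$ and $Z$ are skew-adjoint, so \eqref{split} gives
\[
-2\Re(P_hf,B_hf)=([P_\epsilon,B_h]f,f)+([Z,B_h]f,f)-2\Re((R_h+Z_h)f,B_hf).
\]
The terms containing $Z$ and $Z_h$ are at most $C\epsilon\|f\|^2$, by Lemma \ref{comm}. Hence
\begin{equation}\label{pc}
-2\Re(P_hf,B_hf)\ge\Re(\Op(E_h)f,f)-C\epsilon\|f\|^2-C_\epsilon\|f\|_{-1/2}^2,
\end{equation}
where
\[
E_h=X_\epsilon^\sharp b_h+2b_hX_\epsilon^\sharp\log\mu_h=\mu_h^{-2}X_\epsilon^\sharp\big(q\,n^{-2}m_h(n)^2\big).
\]
The derivative of $\log(r^{-2}m_h(r)^2)$ with respect to $\log r$ lies in $[-4,0]$. Therefore
\[
E_h\ge\frac{m_h(n)^2}{\mu_h^2n^2}\left(X_\epsilon^\sharp q-\frac{2|q|\,|X_\epsilon^\sharp\nu|}{\nu}\right).
\]
Also $|E_h|\le C$ everywhere. By Lemma \ref{escape} there are $c_1,C_1>0$, independent of $h$ and $\epsilon$, such that
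\[
E_h+C_1p_\epsilon^2\langle\zeta\rangle^{-2}+C_1(1-\chi)^2\ge c_1\qquad\text{for }|\zeta|\ge1 .
\]
G\aa rding's inequality now gives
\begin{equation}\label{gard}
\tfrac12c_1\|f\|^2\le\Re(\Op(E_h)f,f)+C_1\|\Lambda^{-1}P_\epsilon f\|^2+C\|u\|_{-2}^2+C_\epsilon\|f\|^2_{-1/2}.
\end{equation}

Because $v$ divides $q$, we can write $B_h=B_h'V+B_h''$, with $B_h'$ and $B_h''$ in a bounded subset of $\Op S^{-1}$. Thus
\[
|(P_hf,B_hf)|=|(B_hP_hf,f)|\le C\big(\|VG\|+\|G\|\big)\|f\| .
\]
Combining this with \eqref{G}, \eqref{pc} and \eqref{gard}, we obtain for all small $\epsilon$
\begin{equation}\label{step1}
\|f\|\le C\big(\|G\|+\|VG\|+\|u\|_{-2}\big)+C_\epsilon\|f\|_{-1/2}.
\end{equation}

\smallskip
{\it Step 2: the fibre average of $G$.}
We have $\|G-G_0\|\le\|VG\|$, so it remains to estimate $G_0$. For small $\delta>0$ and $\xi\ne0$, the set of $\theta$ with $|\xi(e(\theta))|\le\delta|\xi|$ consists of two arcs of length comparable to $\delta$. They depend continuously on $(x,\xi)$. We can therefore choose a real symbol $\omega\in S^0$, depending on $\delta$ but not on $\epsilon$, such that
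\[
|\omega|\le C\delta^{-1/2},\qquad |\xi(e(\theta))|+|v|\le2\delta|\xi|\ \text{ on }\operatorname{supp}\omega,
\]
\[
\frac1{2\pi}\int_0^{2\pi}\omega(x,\theta,\xi,0)^2\,d\theta=1\qquad\text{for }|\xi|\ge1 .
\]
Let $\Omega=\Op(\omega)$. Then $\Omega^*\Omega-\Op(\omega^2)$ has order $-1$, and $G_0$ contains only frequencies with $v=0$. The normalization of $\omega$ therefore gives
\[
\|G_0\|\le\|\Omega G_0\|+C_\delta\|G_0\|_{-1/2}\le\|\Omega G\|+C_\delta\|VG\|+C_\delta\|G\|_{-1/2}.
\]

If $\epsilon\le\delta$, then $|p_\epsilon|\le C\delta|\zeta|$ on the support of $\omega$. So the principal symbol of $\Omega\Lambda^{-1}P_\epsilon$ is bounded by $C\delta^{1/2}$, and
\[
\|\Omega\Lambda^{-1}P_\epsilon f\|\le C\delta^{1/2}\|f\|+C_{\delta,\epsilon}\|f\|_{-1/2}.
\]
By \eqref{G} we also have $\|G\|_{-1/2}\le C\epsilon\|f\|+C_\epsilon\|f\|_{-1/2}$. Using \eqref{G} once more for $\Omega G$, we conclude that
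\begin{equation}\label{step2}
\|G\|\le\big(C\delta^{1/2}+C_\delta\epsilon\big)\|f\|+C_\delta\|VG\|+C_{\delta,\epsilon}\|f\|_{-1/2}.
\end{equation}

\smallskip
{\it Step 3: absorption.}
Insert \eqref{step2} into \eqref{step1}. Choose first $\delta$ and then $\epsilon$ so small that the multiple of $\|f\|$ can be absorbed on the left. Finally, for every $\tau>0$,
\[
\|f\|_{-1/2}\le\tau\|f\|+C_\tau\|f\|_{-3},\qquad \|f\|_{-3}\le\|u\|_{-2}.
\]
Taking $\tau$ small gives \eqref{mainest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inj}]
We have $VP(\varrho u)=0$. By \eqref{mainest}, $\|A_h(\varrho u)\|$ stays bounded as $h\to0$. Hence $u\in H^1(\T)$. Since $Xu$ does not depend on $\theta$, Theorem \ref{energy} gives $Vu=0$ and $Xu=0$. So $u$ is constant, and it vanishes outside $SM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surj}]
We claim that
\begin{equation}\label{closed}
\|\varphi\|_{-1}\le C\|VP\varphi\|_{-2},\qquad\varphi\in C_0^\infty(\operatorname{int}SM).
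\end{equation}
Otherwise there are $\varphi_j$ with $\|\varphi_j\|_{-1}=1$ and $\|VP\varphi_j\|_{-2}\to0$. A subsequence converges to some $\varphi$, weakly in $H^{-1}$ and strongly in $H^{-2}$. The limit is supported in $SM$ and satisfies $VP\varphi=0$. It is nonzero by \eqref{mainest} with $h=1$. This contradicts Theorem \ref{inj}.

Extend $F$ to an element of $H^1(\T)$. By \eqref{closed}, the functional $VP\varphi\mapsto(\varphi,\varrho F)$ is well defined and bounded for the $H^{-2}$ norm. By the Hahn--Banach theorem it is represented by some $U\in H^2(\T)$. This means that $PVU=\varrho F$ in the interior of $SM$. The function $u=\varrho^{-1}VU$ belongs to $H^1$, has zero fibre average and solves $Xu=F$.
\end{proof}

\section{The scattering relation}

In this section we prove Lemma \ref{transfer}. Write $d$ for the common boundary distance function.

Letting two boundary points approach each other shows that $d$ determines the arclength $s$ on $\partial M$. By strict convexity, for either metric any two boundary points are joined by a minimizing geodesic, and it meets $\partial M$ only at its endpoints. Suppose that the Lipschitz function $d$ is differentiable at a pair of distinct points. By the first variation formula, its partial derivatives there give, up to sign, the cosines of the angles of entry and exit of any such geodesic. These angles are therefore the same for $g_1$ and $g_2$.

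Since $g_1$ has no conjugate points, the map from the entry data $(s,\beta)$ to the pair of endpoints is a local $C^1$ diffeomorphism. Thus $d$ is differentiable at the endpoints of almost every geodesic of $g_1$. It follows that the two scattering relations agree almost everywhere, and by continuity they agree everywhere. Corresponding geodesics have the same length $\ell$ by (ii).

Let $\mathcal G_i$ be the space of oriented maximal geodesics of $g_i$ in $M$. We have obtained a bijection $\Theta:\mathcal G_1\to\mathcal G_2$ that preserves endpoints, angles and lengths, and commutes with reversal. To transfer $H^1$ functions we need $\Theta$ to be bi-Lipschitz up to the geodesics tangent to the boundary.

By a {\bf flow box chart} on $\mathcal G_i$ we mean coordinates which, together with a parameter along the orbits, are bi-Lipschitz coordinates on the circle bundle. Near a geodesic transversal to $\partial M$, the entry data $(s,\beta)$ form such a chart for both metrics, and $\Theta$ is the identity in it.

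Near the boundary use smooth coordinates $(r,y)$ in which $M=\{y\ge0\}$. Fix one of the two directions along the boundary. A short geodesic has endpoints $r_-<r_+$, and we put
\[
m=\frac{r_++r_-}2,\qquad k=\frac{(r_+-r_-)^2}4 .
\]
The following lemma takes the place of the fold structure used in \cite{PU}.

\begin{lemma}\label{glancing}
Let $g\in C^{1,1}$ have strictly convex boundary. Then $(m,k)$ is a flow box chart for the short geodesics near any boundary point $(r_*,0)$, uniformly up to $k=0$.
\end{lemma}

\begin{proof}
Nearly tangent geodesics are graphs satisfying $y''=\Gamma(r,y,y')$. Here $\Gamma$ is Lipschitz, and $\Gamma\le-c<0$ near $(r_*,0,0)$ by convexity. The surface $\{y'=0\}$ is thus transversal to the flow. Hence the position $r_0$ and the height $H$ of the maximum of $y$ form a flow box chart. The geodesics meeting $M$ are those with $H\ge0$.

By Taylor's formula,
\[
y(r_0+t)=H-t^2\Psi(t,r_0,H),
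\]
where $\Psi$ is Lipschitz and bounded below by a positive constant. For small $t$ the substitution $\tau=t\sqrt\Psi$ is bi-Lipschitz. Its inverse has the form $t=\tau T(\tau,r_0,H)$, with $T=\Psi^{-1/2}$ Lipschitz and positive. The endpoints correspond to $\tau=\pm\sqrt H$. With $T_\pm=T(\pm\sqrt H,r_0,H)$ we get
\[
m=r_0+\tfrac12\sqrt H\,(T_+-T_-),\qquad k=\tfrac14H\,(T_++T_-)^2 .
\]

Now $|T_+-T_-|\le C\sqrt H$. Moreover, increments between two values of $H$ satisfy $\sqrt H\,|\Delta\sqrt H|\le|\Delta H|$, whichever of the two values is used in the first factor. Therefore, on a small half-neighbourhood of $(r_*,0)$,
\[
\Delta m=(1+o(1))\Delta r_0+O(1)\Delta H,\qquad
\Delta k=o(1)\Delta r_0+\big(T(0,r_*,0)^2+o(1)\big)\Delta H ,
\]
where $o(1)$ tends to zero with the size of the neighbourhood. It follows that $|\Delta m|+|\Delta k|$ is comparable to $|\Delta r_0|+|\Delta H|$.
\end{proof}

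Since $\Theta$ preserves endpoints, it is also the identity in the charts $(m,k)$. By compactness, finitely many charts of the two kinds cover $\mathcal G_1$ and $\mathcal G_2$.

In each chart a first integral $w$ is a function $W$ of the two chart variables. Each orbit meets $SM$ in an interval whose length is comparable to $\ell$. Hence $w\in H^1(SM)$ if and only if, in each chart, $W$ is locally in $H^1$ and
\[
\int\big(|W|^2+|\nabla W|^2\big)\,\ell<\infty ,
\]
the integral being taken with respect to Lebesgue measure. This condition is the same for the two metrics. So $W\circ\Theta^{-1}$ defines a first integral $w'\in H^1(SM_{g_2})$.

At almost every boundary vector, the trace of a first integral is its value on the geodesic through that vector. The scattering relations agree, so $w$ and $w'$ have the same trace. Finally, $\Theta$ commutes with reversal, so $w'$ is even if $w$ is. This proves Lemma \ref{transfer}.

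\section{The energy identity and the geodesic flow}

In this section $g\in C^{1,1}$ is simple, and norms are taken with respect to $d\mu$. We first extend condition (iii) to its natural domain.

\begin{lemma}\label{dens}
If $\varphi\in L^2(\T)$ is supported in $SM$ and $X\varphi\in L^2(\T)$, then $Q(\varphi)\ge c\|\varphi\|^2$.
\end{lemma}

\begin{proof}
Along almost every geodesic, $\varphi$ is an $H^1$ function that vanishes at both endpoints. Let $\tau_\pm$ be the forward and backward exit times. They are continuous on $SM$ by strict convexity, and $X\tau_\pm=\mp1$.

Choose a smooth function $\chi$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and put
\[
\chi_r=\chi(\tau_+/r)\,\chi(\tau_-/r).
\]
This has compact support in the interior of $SM$. The one-dimensional Poincar\'e inequality and Santal\'o's formula give
\[
\|(X\chi_r)\varphi\|^2\le C\int_{\min(\tau_+,\tau_-)\le2r}|X\varphi|^2\,d\mu\ \longrightarrow\ 0 .
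\]
Thus $\chi_r\varphi\to\varphi$ and $X(\chi_r\varphi)\to X\varphi$ in $L^2$. By Friedrichs' lemma, $\chi_r\varphi$ is in turn a limit, in the same sense, of functions in $C_0^\infty(\operatorname{int}SM)$. Now apply (iii).
\end{proof}

This also justifies the remark after Definition \ref{simple}. Let $g\in C^2$. By Sturm theory, a geodesic is free of conjugate points exactly when the first Dirichlet eigenvalue of $-\partial_t^2-K$ along it is positive. This eigenvalue depends continuously on the geodesic and is large for short geodesics. So the absence of conjugate points implies (iii). Conversely, if the eigenvalue is nonpositive on one geodesic, a test function supported on the nearby geodesics contradicts Lemma \ref{dens}.

\begin{proof}[Proof of Theorem \ref{energy}]
For a smooth metric and $u\in C^\infty(\T)$, the Pestov identity \cite{PSU} reads
\begin{equation}\label{pestov}
\|VXu\|^2=\|XVu\|^2-\int K|Vu|^2\,d\mu+\|Xu\|^2 .
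\end{equation}
Mollifications of a $C^{1,1}$ metric converge in $C^1$, and their curvatures converge in $L^1$. Hence \eqref{pestov} holds for $g$ and every smooth $u$.

Now let $u$ be as in the theorem. Then $VXu\in L^2$, and so $XVu=VXu-Yu\in L^2$. The mollifiers $J_r$ commute with $V$. Friedrichs' lemma applied to $Vu$ gives $XVJ_ru\to XVu$ in $L^2$. Since $J_ru\to u$ in $H^1$, we also have
\[
VXJ_ru=XVJ_ru+YJ_ru\to VXu\quad\text{in }L^2 .
\]
Thus \eqref{pestov} holds for $u$.

For $Xu=f_{-1}+f_0+f_1$ we have $\|VXu\|^2-\|Xu\|^2=-\|f_0\|^2$. By \eqref{pestov} and Lemma \ref{dens},
\[
0=Q(Vu)+\|f_0\|^2\ge c\|Vu\|^2+\|f_0\|^2 .
\]
Hence $Vu=0$ and $f_0=0$.
\end{proof}

\end{document}
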